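\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\co}{\mathcal{O}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Runge's method for pairs of quadratic units and a problem of Erd\H{o}s and Graham}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the product of two disjoint blocks of four consecutive positive integers is a square only finitely often. For blocks of length four, this is the case of a question of Erd\H{o}s and Graham left open by Ulas and by Bauer and Bennett. We first prove a general degeneracy theorem for pairs of units in a varying real quadratic field. We deduce that, for a polynomial $f$ of degree at least three with $f^2-4$ squarefree, all but finitely many Pell equations $X^2-Dw^2=4$ have at most one positive solution in which $X$ is a value of $f$. We also show that Cohn's conjecture on the equation $(a^n-1)(b^n-1)=x^2$ has at most finitely many exceptions with $n$ even.
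\end{abstract}

\section{Introduction}
Let $F\in\Z[x]$ be a squarefree polynomial of degree at least three. By Siegel's theorem, each curve $Dw^2=F(x)$ has only finitely many integer points. It is natural to ask how often two different values of $x$ lead to the same $D$, and this is a question about integer points on the surface
\begin{equation}\label{surf}
z^2=F(x)F(y).
\end{equation}
The classical methods for integer points, namely Runge's method and the method of the Subspace Theorem \cite{CZ1,CZ2}, require many components at infinity. The surface \eqref{surf}, viewed as a double cover of $\mathbb{P}^1\times\mathbb{P}^1$, has only two.

One instance of \eqref{surf} has a long history. Erd\H{o}s and Selfridge \cite{ES} showed that a product of two or more consecutive positive integers is never a perfect power. Erd\H{o}s and Graham \cite{EG} then asked whether a product of $r$ disjoint blocks of consecutive integers, each of length at least four, is a square in only finitely many cases. Ulas \cite{Ulas} (for $r=4$ and $r\geq 6$) and Bauer and Bennett \cite{BB} (for $r=3,5$) found that in general it is not.

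\begin{theorem}[Ulas, Bauer--Bennett]\label{UBB}
For every $r\geq 3$, there are infinitely many collections of $r$ disjoint blocks of four consecutive positive integers whose product is a square.
\end{theorem}

This leaves $r=2$, which is \eqref{surf} with
\[
F(x)=x(x+1)(x+2)(x+3)=(x^2+3x+1)^2-1.
\]
So the problem is to decide how often a Pell equation has two solutions whose first coordinates are values of $x^2+3x+1$. For the polynomial $x^2$, the corresponding problem was solved by Cohn \cite{Co1}, who completed work of Ljunggren.

\begin{theorem}[Ljunggren, Cohn]\label{LC}
If $D>1$ is squarefree and $D\neq 1785$, then $x^4-Dw^2=1$ has at most one solution in positive integers.
\end{theorem}

The proof of Theorem \ref{LC} depends on special properties of squares. Our aim is to give a method that applies to general polynomials. In Section \ref{smain} we prove a degeneracy theorem for pairs of units in a common real quadratic field, where the field is allowed to vary. In Section \ref{spell} we deduce an analogue of Theorem \ref{LC}, up to finitely many $D$, for polynomials of any degree $d\geq3$ (Theorem \ref{one}). In Section \ref{sblocks} we show that for two blocks of length four the question of Erd\H{o}s and Graham has a positive answer (Theorem \ref{blocks}). In Section \ref{scohn} we treat the polynomials $x^n$ uniformly in $n$ (Theorem \ref{cohn}). These results are ineffective: we do not determine the exceptions.

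Finiteness statements of this kind are predicted by the $abc$ conjecture and by Vojta's conjectures. Proofs of those conjectures have very recently been announced (they are quoted in \cite[\S3.1]{Ann}), and if confirmed they would give another route to such statements. We have not seen these proofs and make no use of them. Our arguments rest only on classical results.

\section{Runge's method for pairs of quadratic units}\label{smain}
We begin with some notation. Fix $c\in\{1,-1\}$. For real $X>2$ let
\[
\beta(X)=\frac{X+\sqrt{X^2-4c}}{2},\qquad\text{so that}\qquad X=\beta(X)+\frac{c}{\beta(X)}.
\]
We call a pair of integers $X_0,Y_0\geq 3$ a \emph{Pell pair} if $(X_0^2-4c)(Y_0^2-4c)$ is a square. In this case $\beta(X_0)$ and $\beta(Y_0)$ are units in the same real quadratic field. They generate a cyclic group, so
\[
\beta(X_0)=\theta^k,\qquad \beta(Y_0)=\theta^l
\]
for a unit $\theta>1$ and coprime positive integers $k,l$. We call $(k,l)$ the \emph{type} of the pair. The norm of $\theta$ is $c$, and if $c=-1$ then $k$ and $l$ are odd.

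Let $d\geq 1$, let $U$ be a variable, and put $X=U^d+cU^{-d}$. A \emph{system of rank $n$ and ramification $d$} is a tuple of Laurent series $\xi_1,\ldots,\xi_n\in\R((1/U))$ which are integral over $\Z[X]$ and linearly independent over $\R(U)$. Being algebraic, these series converge for large $|U|$. Through $U=\beta(X)^{1/d}$ we view them as analytic functions of $X$ on a right half-plane. For a second system we use the variables $V$ and $Y$.

\begin{theorem}\label{main}
Let $\xi=(\xi_i)$ and $\eta=(\eta_j)$ be systems of ranks $n,n'$ and ramifications $d,d'$, and let $L=\lcm(d,d')$. Let $\mathcal{R}$ be the set of Pell pairs $(X_0,Y_0)$ for which all $\xi_i(X_0)$ and $\eta_j(Y_0)$ are defined and lie in $\Z$.
\begin{enumerate}
\item[(a)] If $nn'\geq 3L$, then $\mathcal{R}$ is not Zariski dense in $\mathbb{A}^2$.
\item[(b)] Suppose that $d=d'=2$, $\xi=(1,\sqrt{aX+b})$ and $\eta=(1,\sqrt{a'Y+b'})$, where $a,b,a',b'\in\Z$, $a,a'>0$, and $aa'$ is a square. Then the set of pairs in $\mathcal{R}$ with $k$ and $l$ both odd is not Zariski dense in $\mathbb{A}^2$.
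\end{enumerate}
\end{theorem}

\begin{remark}
The idea is that, because the unit group has rank one, a proportion at least $1/L$ of the monomials $U^sV^t$ take values in the quadratic field. This supplies many more integer-valued functions than the surface itself does. The use of Kummer coverings to strengthen Runge's method appears in work of Levin \cite{Lev}. When $k$ and $l$ are comparable we conclude with the Subspace Theorem, in the manner of Corvaja and Zannier \cite{CZ1}. Otherwise the spaces of functions have unbounded dimension, and we work with several pairs at once, using Roth's lemma and a probabilistic count as in Faltings and W\"ustholz \cite{FW}.
\end{remark}

The proof needs three lemmas. Put $G=3$ in case (a) and $G=2$ in case (b), so that $nn'\geq GL$. Let $\kappa\geq 0$ be an integer bounding from above the exponents in all the $\xi_i$ and $\eta_j$. The coefficients of these series lie in a number field $K\subset\R$. By Eisenstein's theorem, there is an integer $C_0\geq 2$ with the following property. If $\alpha$ is the coefficient of $U^{\kappa-h}$ in some $\xi_i$, or of $V^{\kappa-h}$ in some $\eta_j$, then
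\begin{equation}\label{eis}
C_0^{h+1}\alpha\in\co_K\quad\text{and}\quad|\sigma(\alpha)|\leq C_0^{h+1}\ \text{ for all }\sigma:K\hookrightarrow\C.
\end{equation}

Let $P=(X_0,Y_0)\in\mathcal{R}$. The values of $U$ and $V$ at $P$ are $U_0=\theta^{k/d}$ and $V_0=\theta^{l/d'}$. Put $u=\log U_0$ and $v=\log V_0$, and assume that $u\leq v$. The \emph{weight} of a monomial $U^pV^q$ is $pu+qv$. The lattice
\[
\Lambda=\{(s,t)\in\Z^2\mid sk/d+tl/d'\in\Z\}
\]
contains $L\Z^2$ and has index at most $L$ in $\Z^2$. For $(s,t)\in\Lambda$, the number $U_0^sV_0^t$ is a power of $\theta$. Let $\varepsilon_{s,t}=\pm1$ be its norm.

Let $M$ be a large constant, to be fixed in Lemma \ref{count}. For $W\geq Mv$, let $\Phi(P,W)$ be the set of functions
\[
\xi_i\eta_j\left(U^sV^t+\varepsilon_{s,t}U^{-s}V^{-t}\right),\qquad 1\leq i\leq n,\quad 1\leq j\leq n',
\]
where $(s,t)\in\Lambda$ satisfies
\begin{equation}\label{region}
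0<su+tv\leq W,\qquad |t|v\leq MW.
\end{equation}
The region \eqref{region} is disjoint from its negative, and the series $\xi_i\eta_jU^sV^t$ are linearly independent over $\R$. Hence so are the members of $\Phi(P,W)$. Let $Q$ be their number.

\begin{lemma}\label{count}
One can choose $M$, depending only on $\xi$ and $\eta$, so that the following holds. Every monomial $U^pV^q$ occurring in a member of $\Phi(P,W)$ satisfies $pu,qv\leq(M+2)W$ and has weight at most $11W/10$. For $-1/10<\mu\leq 3$, fewer than $(\mu+1/10)Q/G$ of these monomials have weight at least $(1-\mu)W$.
\end{lemma}
\begin{proof}
We have $u\leq v\leq W/M$, and \eqref{region} gives $|s|u\leq(M+1)W$. An exponent $(p,q)$ which occurs is bounded in each coordinate by $(s,t)+(\kappa,\kappa)$ or by $-(s,t)+(\kappa,\kappa)$, with $(s,t)$ in \eqref{region}. So its weight is at most $(1+2\kappa/M)W$, and the first assertion holds if $M\geq20\kappa$.

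Let $A=2MW^2/(uv)$ be the area of \eqref{region}. Counting first in $s$ and then in $t$, we find that each class modulo $L\Z^2$ has $AL^{-2}(1+O(1/M))$ points in this region. Since $\Lambda$ contains at least $L$ classes,
\[
Q\geq GA(1-O(1/M)).
\]
If $\mu<-2\kappa/M$, no monomial has weight at least $(1-\mu)W$. Otherwise, such a monomial has $-(M+4)W\leq qv\leq(M+2)W$, and for each $q$ there are at most $(\mu+2\kappa/M)W/u+1$ values of $p$. This gives at most $A(\mu+O(1/M))$ monomials, and the lemma follows for large $M$.
\end{proof}

\begin{lemma}\label{arith}
If $X_0$ and $Y_0$ are large, there are positive integers $D_1\leq e^{O(u)}$ and $D_2\leq e^{O(v)}$ such that
\[
\phi(X_0+D_1h_1,Y_0+D_2h_2)\in\Z[[h_1,h_2]]
\]
for all $\phi\in\Phi(P,W)$. The implied constants depend only on $\xi$ and $\eta$. In particular, $\phi(P)\in\Z$.
\end{lemma}
\begin{proof}
Let $\zeta(X)$ be an analytic root of a polynomial $\Pi\in\Z[X,Z]$. Suppose that $\zeta(X_0)$ lies in a ring $\co\subset\R$ and that $\delta=\Pi_Z(X_0,\zeta(X_0))\neq0$. Substitute $X=X_0+\delta^2h$ and $Z=\zeta(X_0)+\delta w$, and divide by $\delta^2$. The equation $\Pi=0$ then expresses $w$ as an $\co$-multiple of $h$ plus terms of degree at least two in $\co[h,w]$. Solving recursively, we get $\zeta(X_0+\delta^2h)\in\co[[h]]$.

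We apply this to the minimal polynomial of each $\xi_i$, with $\co=\Z$. For large $X_0$, the resulting integers $\delta_i$ are nonzero and bounded by a fixed power of $X_0$. We also apply it to $\beta$, with $\co$ the ring of integers of $\Q(\theta)$ and $\delta^2=X_0^2-4c$. Put $D_1=d^2(X_0^2-4c)\prod_i\delta_i^2$. Then $\xi_i(X_0+D_1h_1)\in\Z[[h_1]]$. Since $\beta(X_0)$ is a unit and $(1+d^2w)^{1/d}\in\Z[[w]]$, we also have
\[
E_1:=U(X_0+D_1h_1)/U_0\in1+h_1\co[[h_1]].
\]
Conjugation in $\co$ takes $\beta(X_0+D_1h_1)$ to the other root $c/\beta(X_0+D_1h_1)$. It therefore takes $E_1$ to $E_1^{-1}$. Define $D_2$ and $E_2$ in the same way. For $(s,t)\in\Lambda$, the expansion of $U^sV^t+\varepsilon_{s,t}U^{-s}V^{-t}$ is the trace of $U_0^sV_0^tE_1^sE_2^t\in\co[[h_1,h_2]]$, and so it has coefficients in $\Z$.
\end{proof}

Now take $m$ pairs $P_1,\ldots,P_m$ as above and write
\[
\mathbf{z}=(z_1,\ldots,z_{2m})=(u_1,v_1,\ldots,u_m,v_m).
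\]
Assume that $z_1\leq\cdots\leq z_{2m}$, that $z_1$ is large, and that $W\geq Mz_{2m}$. Let $\Phi^*$ be the set of products $\phi_1(X_1,Y_1)\cdots\phi_m(X_m,Y_m)$ with $\phi_\nu\in\Phi(P_\nu,W)$. These are linearly independent Laurent series in the variables $U_1,V_1,\ldots,U_m,V_m$. A monomial with exponent $\mathbf{p}\in\Z^{2m}$ has weight $\mathbf{p}\cdot\mathbf{z}$. For the rest of this section, implied constants depend only on $\xi$, $\eta$ and $m$.

\begin{lemma}\label{est}
Let $F$ be a nonzero real linear combination of members of $\Phi^*$, and let $H$ be the sum of the absolute values of its coefficients.
\begin{enumerate}
\item[(i)] Suppose that every monomial of $F$ has weight at most $w$, where $|w|\leq 2W$. Then $|F|\leq H\exp(w+O(W/z_1))$ on the closed polydisc of radius $1$ about $(P_1,\ldots,P_m)$.
\item[(ii)] Suppose that the coefficients of the combination are integers. Then there is a nonzero $N\in\Z[X_1,Y_1,\ldots,X_m,Y_m]$ which is the product of $F$ and a function analytic near $(P_1,\ldots,P_m)$. Its degree in the $h$-th variable is $O(W/z_h)$, and its logarithmic height is $O(\log H+W/z_1)$.
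\end{enumerate}
\end{lemma}
\begin{proof}
Put $A_h=\lfloor(M+2)W/z_h\rfloor$ and $j(\mathbf{p})=\sum_h(A_h-p_h)$. Only exponents with $p_h\leq A_h$ for all $h$ occur in $F$, and by \eqref{eis} the corresponding coefficient is $O(HC_0^{j(\mathbf{p})})$. On the polydisc, the absolute value of the $h$-th of the variables $U_1,V_1,\ldots$ is within a factor $2$ of $e^{z_h}$. So the term with exponent $\mathbf{p}$ is at most
\[
He^{O(W/z_1)}(2C_0)^{j(\mathbf{p})}e^{\mathbf{p}\cdot\mathbf{z}}.
\]
Let $\epsilon=\log(4C_0)/z_1<1$. Then $(4C_0)^{j(\mathbf{p})}\leq\exp(\epsilon(\mathbf{A}-\mathbf{p})\cdot\mathbf{z})$, and the term is at most
\[
He^{O(W/z_1)}2^{-j(\mathbf{p})}\exp(\epsilon\mathbf{A}\cdot\mathbf{z}+(1-\epsilon)w)=2^{-j(\mathbf{p})}H\exp(w+O(W/z_1)).
\]
Summing over $\mathbf{p}$ proves (i).

The ring $\Z[X,U,U^{-1},\xi_1,\ldots,\xi_n]$ is a finite $\Z[X]$-module. Fix a vector of generators, and matrices over $\Z[X]$ which describe multiplication of this vector by $U$, $U^{-1}$ and the $\xi_i$. Do the same for $\eta$. Taking products, tensor products and sums, we obtain a matrix of size $O(1)$ over $\Z[X_1,\ldots,Y_m]$ having $F$ as an eigenvalue. Its entries have degree $O(W/z_h)$ in the $h$-th variable, and the absolute values of their coefficients sum to at most $He^{O(W/z_1)}$. As $F\neq0$, its characteristic polynomial has the form $Z^j(N+Z\chi(Z))$ with $N\neq0$ free of $Z$, and $N=-F\chi(F)$. This proves (ii).
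\end{proof}

We will use the following two standard results.

\emph{Schmidt's Subspace Theorem} \cite[Ch.~7]{BG}. Let $L_1,\ldots,L_Q$ be independent linear forms in $Q$ variables with real algebraic coefficients, and let $\delta>0$. The nonzero $\mathbf{x}\in\Z^Q$ with $\prod_i|L_i(\mathbf{x})|\leq\|\mathbf{x}\|^{-\delta}$ lie in finitely many proper subspaces of $\Q^Q$.

\emph{Roth's lemma} \cite[Lemma 6.3.7]{BG}. Let $N\neq0$ be a polynomial over $\Z$ in $J$ variables, of degree at most $r_h$ in the $h$-th. Let $\mathbf{x}\in\Q^J$ and $0<\sigma\leq1/2$, and write $\mathrm{ht}$ for the logarithmic height. Suppose that $r_{h+1}\leq\sigma r_h$ and $r_h\,\mathrm{ht}(x_h)\geq\sigma^{-1}(\mathrm{ht}(N)+4Jr_1)$ for all $h$. Then $N$ has a nonzero Taylor coefficient at $\mathbf{x}$ whose multi-index satisfies $\sum_h i_h/r_h\leq2J\sigma^{1/2^{J-1}}$.

\begin{proof}[Proof of Theorem \ref{main}]
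Suppose that the set in question is Zariski dense. Then it contains a sequence of pairs $P$ with only finitely many terms on any curve defined over $\Q$. In particular $X_0,Y_0\to\infty$. By symmetry and passage to a subsequence, we may assume that $u\leq v$ throughout, and that $v/u$ either is bounded or tends to infinity.

We first record what Lemma \ref{count} gives for a single set $\Phi=\Phi(P,W)$. In case (a), put
\[
w_i=\left(\frac{11}{10}-\frac{3i}{Q}\right)W,\qquad i=1,\ldots,Q.
\]
Fewer than $i$ monomials have weight at least $w_i$. The $K$-linear combinations of $\Phi$ from which these monomials are absent form a space of dimension at least $Q-i+1$. Choosing $\psi_Q,\psi_{Q-1},\ldots$ in turn, we obtain a basis $\psi_1,\ldots,\psi_Q$ of the $K$-span of $\Phi$ such that every monomial of $\psi_i$ has weight less than $w_i$. The numbers $w_i/W$ have mean at most $-2/5$ and variance less than $1$.

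In case (b), $\Lambda$ consists of the $(s,t)$ with $s+t$ even. Moreover,
\[
\sqrt{aX+b}\in\sqrt a\,U\,\Q[[U^{-2}]],\qquad\sqrt{a'Y+b'}\in\sqrt a\,V\,\Q[[V^{-2}]].
\]
So the coefficient of $U^pV^q$ in any member of $\Phi$ lies in $(\sqrt a)^{p+q}\Q$, and the absence of this monomial is a single linear condition over $\Q$. By Lemma \ref{count} with $\mu=3/2$, fewer than $4Q/5$ rational conditions remove all monomials of weight at least $-W/2$.

\smallskip
Case I: $v/u$ is bounded. Take $W=Mv$. There are then only finitely many possibilities for $\Phi$, and the monomials of weight at least $-2W$ which occur in $\Phi$ lie in a fixed finite set. Passing to a subsequence, we may assume that $\Phi$ is independent of $P$, as are the sets of monomials of weight at least $w_i$ and at least $-W/2$.

In case (b), we obtain a fixed nonzero integer combination $F$ of $\Phi$ whose monomials have weight less than $-W/2$. By Lemmas \ref{arith} and \ref{est}, $F(P)$ is an integer tending to $0$. In case (a), we may take the $\psi_i$ independent of $P$. They are independent linear forms in the members of $\Phi$. For large $W$, the integer vector $(\phi(P))_{\phi\in\Phi}$ has norm at most $e^{2W}$, while
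\[
\prod_{i=1}^Q|\psi_i(P)|\leq e^{-QW/3}.
\]
So the Subspace Theorem applies. In both cases, a fixed nonzero integer combination $F$ of $\Phi$ vanishes at infinitely many $P$. By Lemma \ref{est}(ii), these $P$ lie on a curve defined over $\Q$, a contradiction.

\smallskip
Case II: $v/u\to\infty$. Let $m=50[K:\Q]$ in case (a) and $m=1$ in case (b). Given a large number $R$, choose $P_1,\ldots,P_m$ from the sequence so that $z_1\geq R$ and $z_{h+1}\geq Rz_h$ for all $h$. Take $W=Mz_{2m}$ and let $Q^*=|\Phi^*|$. Consider the linear equations which say that a combination of $\Phi^*$ has no monomial of weight at least $-W/2$.

We claim that the rational solutions have codimension at most $4Q^*/5$. In case (b) this was shown above. In case (a), the products $\psi_{i_1}\cdots\psi_{i_m}$, with one factor for each $P_\nu$, form a basis of the $K$-span of $\Phi^*$. Such a product is a solution if the corresponding numbers $w_{i_\nu}$ have sum at most $-mW/5$. By Chebyshev's inequality, this fails for a proportion at most $25/m$ of the products. So the equations have rank at most $Q^*/(2[K:\Q])$ over $K$. Written in an integral basis of $K$, they have rank at most $Q^*/2$ over $\Q$. This proves the claim.

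A monomial giving one of these equations has $p_hz_h\leq(M+2)W$ for all $h$ and $\mathbf{p}\cdot\mathbf{z}\geq-W/2$. Hence $|p_h|=O(W/z_1)$ for all $h$. By \eqref{eis}, the rational equations may be taken to have integer coefficients of size $e^{O(W/z_1)}$. Also $\log Q^*=O(W/z_1)$. We apply Siegel's lemma to a maximal independent subset of the equations. It gives a nonzero integer combination $F$ of $\Phi^*$, with $\log H=O(W/z_1)$, whose monomials all have weight less than $-W/2$.

For large $R$, Lemma \ref{est}(i) and Cauchy's inequalities show that every Taylor coefficient of $F$ at $(P_1,\ldots,P_m)$ has absolute value at most $e^{-W/3}$. By Lemma \ref{arith}, the coefficient with multi-index $\mathbf{i}$ is rational, with denominator at most $\exp(C_1\mathbf{i}\cdot\mathbf{z})$ for a constant $C_1$. It therefore vanishes whenever $\mathbf{i}\cdot\mathbf{z}<W/(3C_1)$. The same is then true of the polynomial $N$ from Lemma \ref{est}(ii).

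For a constant $C_2\geq1$, the degrees of $N$ are at most $r_h=\lceil C_2W/z_h\rceil$. So every nonzero Taylor coefficient of $N$ satisfies
\begin{equation}\label{index}
\sum_h\frac{i_h}{r_h}\geq\frac{1}{6C_1C_2},
\end{equation}
where $C_1$ and $C_2$ do not depend on $R$. On the other hand, $r_{h+1}/r_h\leq2/R$ and $\mathrm{ht}(N)+8mr_1=O(W/R)$. The $h$-th coordinate of $(P_1,\ldots,P_m)$ has height at least $z_h/2$, and $r_hz_h\geq W$. Thus Roth's lemma applies with $\sigma=O(1/R)$. For large $R$, this contradicts \eqref{index}.
\end{proof}

\section{Polynomial values in Pell equations}\label{spell}
We keep $c=\pm1$, and call $f\in\Q[x]$ \emph{admissible} if $\deg f\geq2$ and $f^2-4c$ has no repeated root. Equivalently, no root of $X^2-4c$ is a critical value of $f$. Let $T_k\in\Z[z]$ be defined by $T_k(t+c/t)=t^k+(c/t)^k$. Its critical values are roots of $X^2-4c^k$. A Pell pair of type $(k,l)$ has the form $(T_k(z),T_l(z))$ with $z=\theta+c/\theta\in\Z$.

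\begin{theorem}\label{one}
Let $f$ be admissible of degree at least three. There are only finitely many Pell pairs $(|f(x)|,|f(y)|)$ with $x,y\in\Z$ and $|f(x)|\neq|f(y)|$. Consequently, for all but finitely many squarefree $D>1$, the equation
\[
X^2-Dw^2=4c
\]
has at most one solution in positive integers with $X=|f(x)|$ for some $x\in\Z$.
\end{theorem}

\begin{remark}
Neither hypothesis can be dropped. Let $c=1$. The polynomial $f=T_3$ is not admissible, and $(f(x),f(T_l(x)))$ is a Pell pair for all $x\geq3$ and all $l$. The polynomial $f=3x^2-1$ is admissible, but $f(xw)=T_2(f(x))$ for each of the infinitely many solutions of $3x^2-2=w^2$.
\end{remark}

We will deduce Theorem \ref{one} from the next result, which also covers quadratic polynomials.

\begin{theorem}\label{types}
Let $f$ and $g$ be admissible, of degrees $d$ and $d'$, with positive leading coefficients. Suppose either that $\gcd(d,d')\geq3$, or that $d=d'=2$ and the product of the leading coefficients is a square. Then only finitely many types occur among the Pell pairs $(f(x),g(y))$ with $x,y$ positive integers.
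\end{theorem}

In particular, the positive integer points on $z^2=(f(x)^2-4c)(g(y)^2-4c)$ with $f(x),g(y)\in\Z$ lie on finitely many curves. We construct the required systems with the help of a simple observation.

\begin{lemma}\label{disj}
Two finite extensions of $\C(X)$ with no common branch point in $\C$ are linearly disjoint over $\C(X)$.
\end{lemma}
\begin{proof}
The intersection of their Galois closures is unramified over the affine line, and so it equals $\C(X)$.
\end{proof}

The extension $\C(U)/\C(X)$ is branched only at $\infty$ and at the roots of $X^2-4c$. Consider an extension of $\C(X)$ which is unramified at these roots. By Lemma \ref{disj}, elements of it which are linearly independent over $\C(X)$ remain so over $\C(U)$.

\begin{proof}[Proof of Theorem \ref{types}]
We first show that the pairs $(x,y)$ are not Zariski dense. For this we may assume that $x$ and $y$ are large. The inverse function $x(X)$ of $f$ near $+\infty$ is a real Laurent series in $1/U$, where $U=\beta(X)^{1/d}$. Choose a positive integer $\lambda$ with $\lambda x(X)$ integral over $\Z[X]$. Since $f$ is admissible, $1,\lambda x,\ldots,(\lambda x)^{d-1}$ is a system of rank $d$ and ramification $d$. The same holds for $g$. If $\gcd(d,d')\geq3$, then $dd'\geq3L$ and Theorem \ref{main}(a) applies.

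Now let $d=d'=2$. Completing the square, we write $X=f(x)$ as
\[
\tilde x^2=aX+b,
\]
where $\tilde x$ is a linear polynomial in $x$ with integer coefficients, positive for large $x$, and $a,b\in\Z$. Here $a$ is the leading coefficient of $f$ times a nonzero square. Admissibility means that $b^2\neq4ca^2$. We treat $g$ in the same way. Then $(1,\tilde x)$ and $(1,\tilde y)$ are systems, and Theorem \ref{main}(b) deals with the pairs for which $k$ and $l$ are odd.

For the remaining pairs we have $c=1$, and by symmetry we may take $k$ even. Put $X'=\theta^{k/2}+\theta^{-k/2}$. Then $(X',g(y))$ is a Pell pair, $f(x)=X'^2-2$, and
\[
\tilde x^2-aX'^2=b-2a\neq0.
\]
If $a$ is a square, this leaves finitely many $x$. Otherwise
\[
\tilde x+X'\sqrt a=\gamma\rho^2,\qquad\rho=\rho_1+\rho_2\sqrt a>0,\qquad\rho_1^2-a\rho_2^2=1,
\]
where $\rho_1,\rho_2\in\Z$ and $\gamma$ lies in a finite set of positive elements of $\Z[\sqrt a]$ of norm $b-2a$. Fix $\gamma$, and let $\bar\gamma$ be its conjugate. The equation
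\[
X'=\frac{\gamma\rho^2-\bar\gamma\rho^{-2}}{2\sqrt a}
\]
defines $\rho$, for large $X'$ and $\rho$, as a real Laurent series in $\beta(X')^{-1/2}$. The finite branch points of $\C(\rho)/\C(X')$ satisfy $X'^2=2-b/a\neq4$.

The functions $1,\tilde x$ are even in $\rho$, and $\rho,\rho^{-1}$ are odd. Each of these two pairs is linearly independent over $\C(X')$, since $\rho^2\notin\C(X')$. Hence $1,\tilde x,\rho_1,\rho_2$ are linearly independent over $\C(X')$. They are integral over $\Q[X']$, so after multiplication by a positive integer they form a system of rank $4$ and ramification $2$. Theorem \ref{main}(a), applied to this system and $(1,\tilde y)$, shows that the pairs $(X',g(y))$ are not Zariski dense. So in all cases the pairs $(x,y)$ lie on finitely many curves.

Suppose now that there is an infinite sequence of pairs with distinct types. By Siegel's theorem for the curves $Dw^2=f(x)^2-4c$ and $Dw^2=g(y)^2-4c$, each quadratic field arises from only finitely many pairs $(x,y)$. In particular $x,y\to\infty$. We may assume that the sequence lies on one branch of a curve, so that $y/x^r$ has a positive limit for some rational $r>0$. Then there are positive integers $p,q$ for which
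\[
\beta(f(x))^p\,\beta(g(y))^{-q}=\theta^{kp-lq}
\]
has a positive limit. These numbers are units of degree at most two with bounded conjugates, so they take finitely many values. A value other than $1$ is irrational and determines the field, so it occurs only finitely often. Thus $kp=lq$ for all but finitely many terms, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
As just noted, each value of $x$ or $y$ occurs in finitely many pairs, so we may assume that $|x|$ and $|y|$ are large. We apply Theorem \ref{types} to those polynomials $\pm f(\pm x)$ with positive leading coefficient. It shows that only finitely many types occur. The entries of the pair are distinct, so by symmetry it is enough to treat a fixed type with $l\geq2$. We then have an integer point on one of the curves
\[
\pm f(y)=T_l(z).
\]
Since $c^l=c$, the two sides have no common critical value. The curve is irreducible by Lemma \ref{disj}. Its projection to the $z$-line has degree $d=\deg f$, with total ramification $l(d-1)$ over $\C$ and $d-\gcd(d,l)$ over $\infty$. By the Riemann--Hurwitz formula, its genus is
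\[
\tfrac12\bigl((l-1)(d-1)+1-\gcd(d,l)\bigr)>0.
\]
Siegel's theorem completes the proof.
\end{proof}

\section{Squares in products of two blocks of consecutive integers}\label{sblocks}
We return to the question of Erd\H{o}s and Graham, that is, to the equation
\begin{equation}\label{EGeq}
x(x+1)(x+2)(x+3)\,y(y+1)(y+2)(y+3)=w^2.
\end{equation}
It has the solution
\[
33\cdot34\cdot35\cdot36\cdot1680\cdot1681\cdot1682\cdot1683=3361826160^2.
\]
Tengely \cite{Ten} used Runge's method to bound the solutions in terms of $y-x$, and solved \eqref{EGeq} for $y-x\leq10^6$. Walsh gave an argument for finiteness based on the $abc$ conjecture (see \cite{BB,Ten}). We prove finiteness with no hypothesis.

\begin{theorem}\label{blocks}
Equation \eqref{EGeq} has only finitely many solutions in integers with $0<x<y$.
\end{theorem}

Together with Theorem \ref{UBB} and \cite{ES}, this shows that a product of $r$ disjoint blocks of four consecutive positive integers is a square infinitely often if and only if $r\geq3$.

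\begin{proof}
Take $c=1$ and $f(x)=2(x^2+3x+1)$. Then
\[
f(x)^2-4=4x(x+1)(x+2)(x+3),\qquad 2f(x)+5=(2x+3)^2.
\]
So $f$ is admissible, and a solution gives a Pell pair $(f(x),f(y))$ of type $(k,l)$ with $k<l$. By Theorem \ref{types} with $g=f$, it is enough to treat a fixed type. There is an integer $z$ with
\[
(2x+3)^2=2T_k(z)+5,\qquad(2y+3)^2=2T_l(z)+5.
\]
The critical values of $T_l$ lie in $\{2,-2\}$, so $2T_l+5$ has $l$ distinct roots. If $l\geq3$, the second equation has finitely many integer solutions by Siegel's theorem. Otherwise $(k,l)=(1,2)$. Then $(2z+5)(2z^2+1)$ is a square, and Siegel's theorem applies again.
\end{proof}

\section{The equation $(a^n-1)(b^n-1)=x^2$}\label{scohn}
The study of the equation
\begin{equation}\label{Ceq}
(a^n-1)(b^n-1)=x^2,\qquad1<a<b,
\end{equation}
began with Szalay \cite{Sza}, who solved it for $(a,b)=(2,3)$. Cohn \cite{Co2} showed that the only solution with $4\mid n$ has $(a,b,n)=(13,239,4)$, and he conjectured that there is no solution with $n\geq5$. Luca and Walsh \cite{LW} solved \eqref{Ceq} for many fixed pairs $(a,b)$ and studied it under the $abc$ conjecture. For even $n>4$, Keskin \cite{Kes} showed that there is no solution with $a,b$ coprime or of opposite parity. Further special cases are in \cite{NTZ}, and \cite{Vir} gives a recent account of the conjecture. We treat all even exponents, with no condition on $a$ and $b$, but only up to a finite set. Our method says nothing about odd $n$.

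\begin{theorem}\label{cohn}
Equation \eqref{Ceq} has only finitely many solutions $(a,b,n,x)$ with $n$ even and $n\geq6$.
\end{theorem}

Theorem \ref{one} handles each exponent separately. To bound the exponent we use an interpolation determinant in the sense of Laurent \cite{Lau}. As in work of Shorey \cite{Sho}, we gain from the fact that one of the numbers involved is very close to $1$.

We need the following case of Philippon's zero estimate \cite[Th.~2.1]{Phi}. Let $\G$ be a product of at most three groups $\G_a$ or $\G_m$ over $\C$, and let $\Sigma\subset\G$ be a finite set containing the identity. Suppose that a nonzero polynomial, of degree at most $D_i\geq1$ in the $i$-th coordinate, vanishes at all sums of three elements of $\Sigma$. Then there is a connected algebraic subgroup $\mathbb{H}\neq\G$ such that $\Sigma$ meets $O(\prod_{i\notin I}D_i)$ cosets of $\mathbb{H}$, for every set $I$ of $\dim\mathbb{H}$ coordinates which are algebraically independent on $\mathbb{H}$. Here and below, implied constants are absolute.

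\begin{lemma}\label{expo}
Let $a,b,l\geq2$ be integers, $p$ a prime and $\theta>1$ a real number such that
\[
2a^p=\theta+\theta^{-1},\qquad2b^p=\theta^l+\theta^{-l}.
\]
Then $p$ is bounded by an absolute constant.
\end{lemma}
\begin{proof}
Assume that $p$ is large. Put $\lambda=\log\theta\geq p\log a$ and $\omega=1+\theta^{-2}$. The linear form
\[
p\log(b/a^l)-(l-1)\log2=\log(1+\theta^{-2l})-l\log\omega
\]
is negative, with absolute value at most $la^{-2p}$. If $l<\sqrt p$, then $b/a^l$ has height $O(l\log a)$. Baker's theorem \cite{BW} then bounds the absolute value from below by $\exp(-O(l\log a\log p))$, which is impossible. So $l\geq\sqrt p$.

Write $l=qp+r$ with $0\leq r<p$, and put $\gamma=b\theta^{-q}a^{-r}$. Then
\begin{equation}\label{gam}
\gamma^p=2^{r-1}\omega^{-r}(1+\theta^{-2l}),\qquad\mathrm{ht}(\gamma)\leq2l\lambda/p,\qquad\mathrm{ht}(\omega)\leq2\lambda.
\end{equation}
Let $S=\lfloor p^{1/10}\rfloor$ and $B=l\lambda/S$, and put
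\[
D_1=\lfloor B\rfloor,\quad D_2=\lfloor B/\lambda\rfloor,\quad L_0=\lfloor p/S^2\rfloor,\quad L_1=\lfloor B/S\rfloor,\quad L_2=\lfloor B/(S\lambda)\rfloor.
\]
These satisfy
\begin{equation}\label{par}
S^8\leq L_0<p,\qquad L_1\geq L_2\geq S^3,\qquad L_1\gg S^9D_2,\qquad L_i\gg D_i/S\quad(i=1,2).
\end{equation}
Let $\Sigma\subset\G_a^2\times\G_m$ consist of the points
\begin{equation}\label{pts}
(x_1,x_2,x_3)=\left(pj_1+(r-1)j_0,\ pj_2-rj_0,\ \gamma^{j_0}2^{j_1}\omega^{j_2}\right),\qquad0\leq j_i\leq L_i.
\end{equation}
If $r=1$, we take $j_1=0$ and omit the coordinate $x_1$, which is then zero. If $r=0$, we likewise take $j_2=0$ and omit $x_2$. Factors belonging to an omitted coordinate are to be left out below.

We claim that no nonzero polynomial of degrees at most $D_1,D_2,S$ vanishes at all the points \eqref{pts} with $0\leq j_i\leq3L_i$. Otherwise, let $\mathbb{H}$ be given by the zero estimate. It is the product of a vector group $\mathbb{H}_a$ and either $\{1\}$ or $\G_m$. For $r\neq0,1$, the number of cosets met by $\Sigma$ is bounded as follows.
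\[
\begin{array}{lll}
\mathbb{H}_a&\text{at least}&\text{at most}\\ \hline
0&L_0L_1L_2&O(D_1D_2S)\\
\text{the line }x_1=0&L_0L_1&O(D_1S)\\
\text{the line }x_2=0&L_0L_2&O(D_2S)\\
\text{any other line}&L_1&O(D_2S)\\
\G_a^2&L_1&O(S)
\end{array}
\]
The first three lower bounds hold because each of $x_1,x_2$ determines $j_0$ modulo $p$. The last two come from varying $j_1$. If only one additive coordinate $x_i$ is present, we get $L_0L_i=O(D_iS)$ when $\mathbb{H}_a=0$, and $L_i=O(S)$ otherwise. Every case contradicts \eqref{par}, which proves the claim.

Let $N=(D_1+1)(D_2+1)(S+1)$. By the claim, the $N$ functions
\begin{equation}\label{fns}
\binom{x_1}{t_1}\binom{x_2}{t_2}x_3^s,\qquad0\leq t_i\leq D_i,\quad0\leq s\leq S,
\end{equation}
have a nonzero determinant $\Delta$ at some $N$ of these points. At the points we have $|x_i|\leq6p^2D_i$ for $i=1,2$. For complex $x$ and $0\leq t\leq D$,
\begin{equation}\label{binom}
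\left|\binom xt\right|\leq e^D(1+|x|/D)^D.
\end{equation}
So $\Delta$ is an integer polynomial in $\gamma,2,\omega$, of degrees at most $3NSL_0$, $3NSL_1$, $3NSL_2$, whose coefficients have absolute values summing to at most $e^{O(NB\log p)}$. Since $\Delta$ lies in a quadratic field, Liouville's inequality and \eqref{gam} give
\begin{equation}\label{low}
\log|\Delta|\geq-O(NB\log p).
\end{equation}

By \eqref{gam}, at each point we have $x_3=2^{x_1/p}\omega^{x_2/p}e^y$, where $y=(j_0/p)\log(1+\theta^{-2l})$. In this way we regard \eqref{fns} as entire functions of $(x_1,x_2,y)$. Replace each point by $(\zeta_1x_1,\zeta_2x_2,\zeta_3y)$. This gives an entire function $\Delta(\zeta_1,\zeta_2,\zeta_3)$ with $\Delta(1,1,1)=\Delta$. We have $\log\omega\leq e^{-2\lambda}$, $|y|\leq3e^{-2l\lambda}$ and $S|x_i|/p=O(B)$. Together with \eqref{binom}, these show that
\[
|\Delta(\zeta)|\leq e^{O(NB\log p)}\quad\text{for}\quad|\zeta_1|\leq e,\ |\zeta_2|\leq e^\lambda,\ |\zeta_3|\leq e^{l\lambda}.
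\]

Give an exponent $(n_1,n_2,n_3)$ the weight $n_1+n_2\lambda+n_3l\lambda$. Expand the functions \eqref{fns} in power series. By multilinearity, every exponent occurring in $\Delta(\zeta)$ is a sum of $N$ distinct exponents. An exponent of weight at most $S^{1/3}B$ has $n_3=0$, so there are $O(S^{2/3}D_1D_2)$ of them, which is less than $N/2$. Thus every exponent in $\Delta(\zeta)$ has weight at least $NS^{1/3}B/2$. The sum of $e^{-\text{weight}/2}$ over all exponents is $O(1)$, so Cauchy's inequalities give
\[
\log|\Delta|\leq-\tfrac14NS^{1/3}B+O(NB\log p).
\]
For large $p$, this contradicts \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohn}]
The integer $n/2\geq3$ has a divisor $p$ which is $4$ or an odd prime. A given pair $(a^n,b^n)$ arises from only finitely many $(a,b,n)$. So we may replace $a$ and $b$ by their $n/(2p)$-th powers and assume that $n=2p$. With $c=1$, the pair $(2a^p,2b^p)$ is then a Pell pair with distinct entries. For each $p$ there are finitely many such pairs, by Theorem \ref{one} with $f=2x^p$. It remains to bound the prime $p$.

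Write the pair as $(T_k(z),T_l(z))$ with $k<l$ coprime. If $k$ or $l$ is even, then $a^p$ or $b^p$ equals $(w^2-2)/2$ for an integer $w$. Schinzel and Tijdeman \cite{ST} proved that if a fixed polynomial over $\Q$ with at least two distinct roots takes the value $y^p$ at an integer, where $y\in\Z$ and $|y|>1$, then $p$ is bounded. So we may assume that $k$ and $l$ are odd.

Put $\tau=-\theta^2$. For odd $j$ we have $T_j(z)/z=\theta^{1-j}(\tau^j-1)/(\tau-1)$. Since $k$ and $l$ are coprime, it follows that the integers $T_k(z)/z$ and $T_l(z)/z$ are coprime. Hence
\[
\theta+\theta^{-1}=z=\gcd(2a^p,2b^p)=2\gcd(a,b)^p.
\]
As $z\geq3$, we have $\gcd(a,b)\geq2$. Lemma \ref{expo}, with $\gcd(a,b)$ in place of $a$, now bounds $p$.
\end{proof}

\end{document}
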